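\documentclass[oneside,a4paper,12pt,leqno]{amsart}
\usepackage{amssymb,amsmath}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{claim}[equation]{Claim}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{maincor}{Corollary}
\newtheorem*{rigthm}{Theorem~\ref{th:rigid}}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}

\newcommand{\conv}[1]{\par\medskip\noindent\vrule width 1mm\hskip 4mm
\parbox{0.92\textwidth}{#1}\par\medskip}
\newcommand\af{\mathfrak a}
\newcommand\B{\mathcal B}
\newcommand\F{\mathcal F}
\newcommand\G{\Gamma}
\newcommand\g{\gamma}
\newcommand\e{\varepsilon}
\newcommand\la{\lambda}
\newcommand\f{\varphi}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\E{\mathbf E}
\renewcommand\P{\mathbf P}
\newcommand\one{\mathbf 1}
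\newcommand\ch{\check}
\DeclareMathOperator\dep{dep}
\DeclareMathOperator\Leb{Leb}
\DeclareMathOperator\dist{dist}
\DeclareMathOperator\pr{pr}

\begin{document}

\title[Singularity of harmonic measure in rank at most three]
{Singularity of harmonic measure for lattices\\ of rank at most three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study finitely supported Zariski dense random walks on irreducible lattices
in semisimple Lie groups of real rank at most three. If the lattice is not
cocompact (for example, $SL(4,\Z)$), then the harmonic measure of every such
walk has smaller Hausdorff dimension than the flag space, and hence is singular.
If the lattice is cocompact and the support contains an element of infinite
order, the same holds for all weights outside a proper analytic subset, which we
describe by explicit inequalities. The proof treats a sample path as a directed
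polymer in the maximal flat joining its limit flags.
\end{abstract}

\maketitle

\section*{Introduction}

A product $x_n=h_1h_2\cdots h_n$ of independent random matrices with a common
distribution $\mu$ on $SL(d,\R)$ has an asymptotic direction. When the support
of $\mu$ generates a Zariski dense subgroup, this direction is a full flag in
$\R^d$, and its law $\nu$ is the \emph{harmonic measure} of the random walk. The
same construction applies to any semisimple Lie group $G$, the \emph{flag space}
being the quotient $\B=G/P$ by a minimal parabolic subgroup. A basic question
about $\nu$ is whether it is absolutely continuous or singular with respect to
the smooth measure class on $\B$.

\medskip

Furstenberg \cite{Fur71} found absolutely continuous harmonic measures for
certain random walks on lattices, but these walks have infinite support.
Kaimanovich and Le Prince \cite{KLP} constructed on every finitely generated
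Zariski dense subgroup of $SL(d,\R)$ a finitely supported walk whose harmonic
measure is singular, and conjectured that finite support always forces
singularity. There are counterexamples on dense subgroups \cite{BPS,Bou}, and the
conjecture is now usually stated as follows.

\medskip
\noindent\textsc{Conjecture} (Kaimanovich--Le Prince). If the support of $\mu$ is
finite and generates a discrete Zariski dense subgroup, then $\nu$ is singular.
\medskip

In rank one, the case of non-cocompact lattices goes back to Guivarc'h and Le Jan
\cite{GLJ}; see \cite{BHM,GT} for later developments. Cocompact Fuchsian groups
were recently settled by B\'enard \cite{Ben} and by Kosenko and Tiozzo \cite{KT}.
Bogachev \cite{Bog} then treated cocompact Kleinian groups and many other real
hyperbolic lattices. In higher rank, Kim and Zimmer \cite{KZ} proved singularity
for subgroups of infinite covolume when $G$ has property~(T), as did Lee, Tiozzo
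and Van Limbeek \cite{LTV} for symmetric walks. None of these results covers a
walk generating a lattice of higher rank.

\medskip

Our subject is lattices of rank two and three. Let $G$ be a connected semisimple
real algebraic Lie group without compact factors. Write $\dim\nu$ for the
smallest Hausdorff dimension of a set of full measure $\nu$. The inequality
$\dim\nu<\dim\B$ implies that $\nu$ is singular.

\begin{mainthm}
Suppose that $G$ has real rank at most three. Let $\G$ be an irreducible lattice
in $G$, and let $S\subset\G$ be a finite set generating a Zariski dense subgroup.
\begin{itemize}
\item[(i)] If $\G$ is not cocompact, then $\dim\nu<\dim\B$ for every probability
measure with support $S$.
\item[(ii)] If $\G$ is cocompact and $S$ contains an element of infinite order,
then $\dim\nu<\dim\B$ for all probability measures with support $S$ outside a
closed, nowhere dense analytic set of Lebesgue measure zero. If $S=S^{-1}$, the
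same is true within the family of symmetric measures.
\end{itemize}
\end{mainthm}

Together with the theorem of Kim and Zimmer quoted above, this gives

\begin{maincor}
The Conjecture holds for every discrete Zariski dense subgroup of $SL(3,\R)$ or
$SL(4,\R)$ which is not a cocompact lattice. For a torsion-free cocompact lattice
in these groups it holds for every finite generating set and almost every choice
of weights.
\end{maincor}

The exceptional set in (ii) can be described exactly. Denote by $\tau$ the sum of
the positive roots counted with multiplicities, by $\ell(g)$ the Jordan
projection of $g\in G$, by $\la$ the Lyapunov vector of the walk and by $h$ its
asymptotic entropy. For $SL(d,\R)$ one has $\tau(a)=\sum_{i<j}(a_i-a_j)$, and
$\ell(g)$ lists the logarithms of the moduli of the eigenvalues of $g$ in
decreasing order. Let $\pi(g)$ be the probability that the walk ever visits $g$.

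\begin{rigthm}
For a finitely supported Zariski dense walk on an irreducible lattice $\G$ of
rank at most three, the following conditions are equivalent:
\begin{itemize}
\item[(a)] $\dim\nu=\dim\B$;
\item[(b)] $h=\tau(\la)$;
\item[(c)] $\pi(g)\le e^{-\tau(\ell(g))}$ for every $g\in\G$.
\end{itemize}
The measures with a given support which satisfy them form an analytic set.
\end{rigthm}

Thus an equality between two averages forces an inequality at \emph{every} group
element. This is a higher rank counterpart of the rigidity theorem of Blach\`ere,
Ha\"issinsky and Mathieu \cite{BHM} for the Green metric of a hyperbolic group.
In particular, a single atom with $\mu(g)>e^{-\tau(\ell(g))}$ makes $\nu$
singular, whatever the other atoms are.

\medskip

Here is the idea of the proof. Let $r$ be the rank. The two limit flags of a
bilateral sample path determine a maximal flat, and so an orbit of the diagonal
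group $A\cong\R^r$ in $X=\G\backslash G$. The path follows this flat with
velocity $\la$ and fluctuates diffusively in the $r-1$ transversal directions.
It resembles a \emph{directed polymer} whose environment is the $A$-orbit. For
polymers in an independent environment, any amount of disorder has a macroscopic
effect when there are at most two transversal dimensions \cite{CH,CSY,CV,Lac}.
This is the origin of the condition $r\le3$.

Our environment is far from independent, since it is determined by the path, so
no theorem about polymers applies directly. We proceed in four steps, assuming
that $h=\tau(\la)$. First, a counting argument shows that events which are rare
for the Haar measure on $X$ are also rare along the path. Second, away from the
path the $A$-orbit equidistributes exponentially fast. The total influence of the
path on the orbit per unit time is therefore a well defined linear functional,
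which we call the \emph{bias}. It depends analytically on $\mu$. Third, for
$r\le3$ the first step forces the bias of the walk, or of its time reversal, to
vanish. This gives Theorem~\ref{th:rigid}. Finally, a deep cusp excursion of the
flat is an obstacle for the path, and it leaves a wake on both sides. We place
two obstacles one behind the other. Vanishing of the bias then says that the
convolution of two non-zero compactly supported wake profiles is zero, which is
impossible.

Several ideas are borrowed. The coarse graining by parabolic boxes and the use of
a quadratic statistic in the borderline dimension are modelled on Lacoin's work
\cite{Lac}; see also \cite{JL} for the use of rare events along the path.
Counting lattice points by mixing is Margulis' method (see \cite{EM}). The
passage from nearly full dimension to equidistribution by means of a spectral gap
is in the spirit of \cite{KL,BHZ}. The cumulant estimate is that of Bj\"orklund
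and Gorodnik \cite{BG}.

\medskip

Three questions are left open by our arguments.

\medskip

1. We do \emph{not} prove that the exceptional set in (ii) is empty, so the
Conjecture for cocompact lattices is obtained only for generic weights. To
complete it in rank at most three, it would suffice to find for each $\mu$ one
element violating (c).

\medskip

2. Do the conditions (a)--(c) imply absolute continuity?

\medskip

3. The effect of the bias over a time $n$, compared with the natural
fluctuations, is of order $n^{(3-r)/4}$. The method therefore stops at rank
three. For polymers with three or more transversal dimensions small disorder is
indeed irrelevant, and we make no claim about $r\ge4$.

\medskip

Sections~\ref{sec:mix} and~\ref{sec:RW} contain the background on mixing and on
random products. The first two steps occupy Sections~\ref{sec:entr}
and~\ref{sec:equi}, and the bias is introduced in Section~\ref{sec:bias}; up to
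this point the rank is arbitrary. Theorem~\ref{th:rigid} and part (ii) of the
Main Theorem are proved in Section~\ref{sec:low}, and part (i) in
Section~\ref{sec:cusp}.

\section{Lattices and mixing}\label{sec:mix}

\conv{Throughout, $G$ is the identity component of the group of real points of a
semisimple linear algebraic group. It has no compact factors, its real rank is
$r\ge1$, and $\G$ is an irreducible lattice in $G$. The letters $C$ and $c$
denote positive constants which may change from line to line.}

Fix an Iwasawa decomposition $G=KAN$ with $A=\exp\af$. Let $M$ be the centralizer
of $A$ in $K$, let $N^-$ be opposite to $N$, and put $P=MAN$, $P^-=MAN^-$. The
spaces $\B=G/P$ and $\B^-=G/P^-$ carry $K$-invariant Riemannian metrics and
$K$-invariant probability measures, both denoted by $\Leb$. The \emph{depth}
$\dep(a)$ of $a\in\af$ is the minimum of $\alpha(a)$ over the simple roots
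$\alpha$, so that $\af_+=\{\dep\ge0\}$ is the closed positive Weyl chamber. Put
$H=\ker\tau$. As $\tau>0$ on $\af_+\setminus\{0\}$,
\begin{equation}\label{eq:neg}
\tau(a)\le0\quad\Longrightarrow\quad\dep(a)\le-c|a|\;.
\end{equation}
Let $\kappa:G\to\af_+$ be the Cartan projection, $|g|=|\kappa(g)|$, and
$\ell(g)=\lim\kappa(g^n)/n$. Recall that
$|\kappa(g_1gg_2)-\kappa(g)|\le|g_1|+|g_2|$.

We give $G$ the standard left invariant and right $K$-invariant Riemannian
metric. It descends to $X=\G\backslash G$, whose invariant probability measure is
denoted by $m$. Functions on $X$ are also regarded as functions on $G$. Put
$X_k=\{\G g:|g|\le k\}$. In any of these spaces, $E^{(n)}$ stands for the
$e^{-n}$-neighbourhood of a set $E$.

The following standard facts are used freely. An element $g$ acts on $\B$ and
$\B^-$, and on the right on $G$ and $X$, with Lipschitz constant at most
$e^{C|g|}$. The injectivity radius on $X_k$ is at least $e^{-Ck}$ for $k\ge1$.
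For $u\in N$ the number $1+|u|$ is comparable with $\log(2+d_N(e,u))$, where
$d_N$ is the intrinsic metric of $N$. The map $u\mapsto e^{-a}ue^a$ multiplies
$d_N$ by at most $e^{-\dep(a)}$ if $a\in\af_+$, and by at most $e^{Ct}$ if
$\dep(a)\ge-t$ with $t\ge0$. Finally, discreteness of $\G$ and the formula for
the Haar measure in Cartan coordinates give
\begin{equation}\label{eq:count}
\#\{\g\in\G:|\kappa(\g)-a|\le t\}\le Ce^{\tau(a)+Ct}\;.
\end{equation}

\begin{defn}
A function $\f:X\to\R$ has \emph{complexity at most} $k\ge1$ if it is bounded by
$e^k$, is $e^k$-Lipschitz, and is constant outside $X_k$. A \emph{test function}
is a right $M$-invariant function of finite complexity. We write
$\f^\circ=\f-m(\f)$.
\end{defn}

\begin{thm}[{\cite[Theorem 1.1]{BEG}}]\label{th:mix}
For each $p\ge2$ there are $C,c>0$ such that, for all functions $\f_1,\dots,\f_p$
of complexity at most $k$ and all $g_1,\dots,g_p\in G$,
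$$
\Big|\int\prod_i\f_i(xg_i)\,dm(x)-\prod_im(\f_i)\Big|
\le\exp\Big(Ck-c\min_{i\ne j}|g_i^{-1}g_j|\Big)\;.
$$
\end{thm}

The strong spectral gap assumed in \cite{BEG} holds for all irreducible lattices
\cite{KS}. The theorem is stated there for $C_c^\infty$ functions and Sobolev
norms; our form follows by subtracting constants and mollifying. We record two
consequences.

\begin{lem}\label{lem:two}
Let $\mathcal O=\{g:|g|\le1\}$. Suppose that $F:\mathcal O\times X\to[0,\infty)$
is $e^k$-Lipschitz in the first variable and of complexity at most $k$ in the
second. Then for all $a\in\af$
$$
\int_{\mathcal O}F(g,\G ge^a)\,dg\le C\sup_gm(F(g,\cdot))+e^{Ck-c|a|}\;.
$$
\end{lem}

\begin{proof}
Cover $\mathcal O$ by $O(\rho^{-\dim G})$ balls of a small radius $\rho$. On each
ball freeze the first variable, majorize the indicator of the ball by a Lipschitz
bump, and apply Theorem~\ref{th:mix}. The total error is at most
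$Ce^k\rho+\rho^{-C}e^{Ck-c|a|}$. Take $\rho$ of order $e^{-c'|a|}$ with $c'$
small.
\end{proof}

\begin{lem}[cf.\ \cite{BG}]\label{lem:cum}
Fix test functions $\f_1,\dots,\f_p$, $p\ge2$. The joint cumulant of the random
variables $\f_i(xe^{a_i})$ on $(X,m)$ is $O(e^{-c\Delta})$, where $\Delta$ is the
diameter of $\{a_1,\dots,a_p\}$.
\end{lem}

\begin{proof}
Take a large number $q>p$. For $1\le j\le p+1$ partition the points into clusters
by joining those at distance at most $q^{-j}\Delta$. These partitions are
non-trivial and increasingly fine, so two consecutive ones coincide. Hence for
some $\rho\ge q^{-p-1}\Delta$ the clusters have diameter at most $p\rho$ and are
$q\rho$-separated. Apply Theorem~\ref{th:mix} to the products over the clusters,
each centred at one of its points. All joint moments factorize over the clusters
up to $O(e^{C\rho-cq\rho})$, which is $O(e^{-\rho})$ if $q$ is large. A cumulant
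vanishes when this factorization is exact.
\end{proof}

\section{Random products}\label{sec:RW}

\conv{From now on $\mu$ is a probability measure on $\G$ whose support is finite
and generates a Zariski dense subgroup. Constants may depend on $\mu$. Measures
``near'' a given one always have the same support.}

Let $(h_n)_{n\in\Z}$ be independent with law $\mu$, and define the bilateral path
by $x_0=e$, $x_{n+1}=x_nh_{n+1}$. We write $\P$ and $\E$ for probability and
expectation, $T$ for the shift of the increments, and $\F_n$ for the
$\sigma$-algebra generated by the \emph{future} increments $h_j$, $j>n$. The
sequence $(x_{-n})_{n\ge0}$ is the walk governed by $\ch\mu(g)=\mu(g^{-1})$.

The \emph{Iwasawa cocycle} $\sigma:G\times\B\to\af$ is defined by
$gy\in Ke^{\sigma(g,yP)}N$ for $y\in K$. If $(\xi,\eta)$ lies in the open
$G$-orbit in $\B^-\times\B$, there is a unique \emph{frame}
$z=z(\xi,\eta)\in KN/M$ with $zP^-=\xi$ and $zP=\eta$. For other pairs we put
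$|z|=\infty$. One has
\begin{equation}\label{eq:equiv}
g\,z(\xi,\eta)=z(g\xi,g\eta)\,e^{\sigma(g,\eta)}\;.
\end{equation}
It follows that if $|z(\xi,\eta)|\le t$ with $t\ge1$, then moving the two flags
by $\rho\le e^{-Ct}$ moves the frame by at most $e^{Ct}\rho$.

The next theorem collects classical results of Furstenberg, Guivarc'h--Raugi,
Goldsheid--Margulis, Le Page and Guivarc'h.

\begin{thm}[{see \cite[Chapters 10, 13, 14]{BQ}}]\label{th:class}
There is a unique $\mu$-stationary probability measure $\nu$ on $\B$, and a
unique $\ch\mu$-stationary one $\ch\nu$ on $\B^-$. Almost surely $\kappa(x_n)/n$
and $\ell(x_n)/n$ converge to $\la=\iint\sigma\,d\mu\,d\nu$, and $\dep(\la)>0$.
Moreover,
\begin{gather}
\sup_{\zeta,\zeta'\in\B}\P\big(d(x_n\zeta,x_n\zeta')\ge e^{-cn}\big)\le Ce^{-cn}\;,
\label{eq:contr}\\
\sup_\xi\nu\{\eta:|z(\xi,\eta)|\ge t\}+\sup_\eta\ch\nu\{\xi:|z(\xi,\eta)|\ge t\}
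\le Ce^{-ct}\;.\label{eq:tail}
\end{gather}
\end{thm}

Inequality \eqref{eq:tail} is Guivarc'h's H\"older regularity theorem in the
fundamental proximal representations, because $e^{|z|}$ is bounded by a negative
power of the distance to the complement of the open orbit. We fix $R_0$ for which
its right-hand side at $t=R_0$ is at most $1/2$.

By \eqref{eq:contr}, the iterates of $\int\sigma(g,\cdot)\,d\mu(g)-\la$ under the
Markov operator are exponentially small. Hence
$\sigma(h_n\cdots h_1,\zeta)-n\la$ is, up to a bounded error, a martingale with
bounded increments, and Azuma's inequality gives
\begin{equation}\label{eq:gauss}
\sup_{\zeta\in\B}\P\big(|\sigma(x_n,\zeta)-n\la|\ge t\big)\le Ce^{-ct^2/n}\;.
\end{equation}

\begin{lem}\label{lem:pert}
Fix $\mu_0$, with harmonic measure $\nu_0$. For each $\theta>0$, all $\mu$
sufficiently near $\mu_0$ satisfy
$$
\nu(E)\le e^{\theta n}\big(\nu_0(E^{(n)})+Ce^{-n}\big)\;,\qquad E\subset\B,\ n\ge1\;.
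$$
The vector $\la$ is continuous in $\mu$, and the constants in
\eqref{eq:contr}--\eqref{eq:gauss} can be chosen uniformly near $\mu_0$.
\end{lem}

\begin{proof}
If $\mu\le e^{\theta'}\mu_0$, then passing from $\mu_0$ to $\mu$ multiplies the
probability of an event depending on $j$ increments by at most $e^{\theta'j}$.
This gives uniformity in \eqref{eq:contr}, hence in \eqref{eq:gauss}, and
continuity of $\la$. Next write $\nu=\mu^{*j}*\nu\le e^{\theta'j}\mu_0^{*j}*\nu$
with $j=qn$, and compare $\mu_0^{*j}*\nu$ with $\mu_0^{*j}*\nu_0=\nu_0$ by
\eqref{eq:contr}. For $q$ large and $\theta'=\theta/q$ this is the displayed
inequality. Apply it to $E=\{\eta:|z(\xi,\eta)|\ge t\}$ and $n=\lceil Ct\rceil$,
so that $|z|\ge t-1$ on $E^{(n)}$, and argue likewise for $\ch\nu$. This gives
uniformity in \eqref{eq:tail}.
\end{proof}

The \emph{limit flags} $\eta_0\in\B$ and $\xi_0\in\B^-$ are defined by
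$x_n\nu\to\delta_{\eta_0}$ and $x_{-n}\ch\nu\to\delta_{\xi_0}$ as $n\to+\infty$.
Put $\eta_n=\eta_0\circ T^n=x_n^{-1}\eta_0$ and
$\xi_n=\xi_0\circ T^n=x_n^{-1}\xi_0$. Then $\eta_n$ is $\F_n$-measurable with law
$\nu$, whereas $\xi_n$ depends only on the $h_j$ with $j\le n$ and has law
$\ch\nu$. Put
$$
z_n=z(\xi_n,\eta_n)\;,\qquad s_n=\sigma(x_n,\eta_n)\;,\qquad n\in\Z\;.
$$
The differences $s_{n+1}-s_n=s_1\circ T^n$ are bounded and $\F_n$-measurable. By
\eqref{eq:equiv},
\begin{equation}\label{eq:shift}
x_nz_n=z_0e^{s_n}\;,\qquad\text{so that}\qquad\G z_0e^a=\G z_ne^{a-s_n}\;.
\end{equation}
Thus $s_n$ is the position of the walk in the flat $z_0A$, and $|z_n|$ measures
its distance from this flat.

Let $y_n\in K/M$ be defined by $y_nP=\eta_n$, so that $z_n\in y_nN$. Deep in the
positive chamber the flat forgets the past:
\begin{equation}\label{eq:forget}
d(z_ne^a,y_ne^a)\le Ce^{C|z_n|-\dep(a)}\;,\qquad a\in\af_+\;.
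\end{equation}

\emph{Time reversal} replaces $(\mu,x_n,P,\af_+)$ by
$(\ch\mu,x_{-n},P^-,-\af_+)$. It exchanges the two limit flags and changes the
signs of $\la$ and $\tau$. The frame $z_0$ becomes the frame $\ch z_0\in KN^-/M$
of the same pair of flags. Since an Iwasawa projection is no longer than the
Cartan projection,
\begin{equation}\label{eq:rev}
\ch z_0=z_0e^\omega\;,\qquad\omega\in\af\;,\quad|\omega|\le|z_0|\;.
\end{equation}
Every statement below has a reversed version.

\section{Entropy and dimension}\label{sec:entr}

The asymptotic entropy $h$ is the almost sure limit of
$-\frac1n\log\mu^{*n}(x_n)$, see \cite{KV}. So a set containing $x_n$ with
probability bounded away from zero has at least $e^{nh-o(n)}$ elements. By
\eqref{eq:count}, $h\le\tau(\la)$.

\begin{defn}
The measure $\mu$ is \emph{extremal} if $h=\tau(\la)$.
\end{defn}

This property is preserved by time reversal.

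For $g=g_1e^{\kappa(g)}g_2$ with $g_1,g_2\in K$, define the \emph{shadow}
$$
O_g=g\,\{\eta:|z(g_2^{-1}P^-,\eta)|\le R_0\}\;.
$$
It is the image under $g_1e^{\kappa(g)}$ of a fixed compact subset of $N^-P/P$.
Therefore
\begin{equation}\label{eq:shadow}
g\nu(O_g)\ge\tfrac12\;,\qquad
\Leb\big(O_g^{(n)}\big)\le Ce^{-\tau(\kappa(g))}\quad\text{for }n\ge C(1+|g|)\;.
\end{equation}

\begin{prop}\label{pr:drop}
If $\mu$ is not extremal, then $\dim\nu<\dim\B$.
\end{prop}

\begin{proof}
Let $E_n$ be the union of the shadows of those $g$ for which
$\mu^{*n}(g)\ge e^{-n(h+\e)}$ and $|\kappa(g)-n\la|\le\e n$. By stationarity and
\eqref{eq:shadow}, $\nu(E_n)\ge1/3$ for large $n$. If $\e$ is small and $q$ is
large, then $\Leb(E_n^{(qn)})\le Ce^{-cn}$. Thus $E_n$ is covered by
$Ce^{qn\dim\B-cn}$ balls of radius $e^{-qn}$. The set $\limsup E_n$ has positive
measure and dimension at most $\dim\B-c/q$. The union of its $\G$-translates has
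the same dimension, and has full measure because $T$ is ergodic.
\end{proof}

Choose a basis $e_2,\dots,e_r$ of $H$, and define the parabolic dilations
$D_n:\R^r\to\af$ and the boxes $Q_n$ by
$$
D_n(v)=nv_1\la+\sqrt n\sum_{i\ge2}v_ie_i\;,\qquad
Q_n=D_n\big([-\tfrac12,\tfrac12)^r\big)\;.
$$
The volume $|Q_n|$ is proportional to $n^{(r+1)/2}$. By \eqref{eq:gauss} we can
take the $e_i$ so long that, for large $n$ and $|j|\le6n$,
\begin{equation}\label{eq:box}
\P\big(\|D_n^{-1}(s_j-j\la)\|_\infty\le\tfrac14\big)\ge\tfrac12\;,
\end{equation}
and likewise for the reversed walk.

\begin{thm}\label{th:rare}
If $\mu$ is extremal, then for all $n\ge1$ and all $M$-invariant Borel sets
$E\subset X_n$
$$
\frac1{|Q_n|}\int_{Q_n}\P(\G z_0e^a\in E)\,da\le C\,m\big(E^{(n)}\big)^{1/r}+Ce^{-n}\;.
$$
\end{thm}

\begin{proof}
Call the left-hand side $p$. We may assume that $p\ge2e^{-n}$. Let $d=\dim G$,
and let $V_\rho$ be the ball of radius $\rho$ about $e$ in $G$. Take
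$\rho=e^{-C_0n}$, with $C_0\ge1$ so large that balls of radius $10\rho$ centred
in $X_n$ are embedded. There is a set $Y\subset\{|g|\le n\}$ such that
$$
E\subset\G YV_\rho\;,\qquad\#Y\le C\rho^{-d}m\big(E^{(n)}\big)\;.
$$
If $C_1$ is large, then for $g,g'\in Y$ and $\dep(a)\ge C_1n$
\begin{equation}\label{eq:link}
\#\{\g\in\G:gV_\rho e^a\cap\g g'V_\rho\ne\varnothing\}\le C\rho^de^{\tau(a)}\;.
\end{equation}
Indeed, for each such $\g$ the set $gV_{2\rho}\cap\g g'V_{2\rho}e^{-a}$ contains
a translate of $V_\rho\cap e^aV_\rho e^{-a}$, which has volume at least
$c\rho^de^{-\tau(a)}$. These sets are disjoint, and by Theorem~\ref{th:mix} their
total volume is at most $C\rho^{2d}+e^{Cn-c|a|}\le C\rho^{2d}$.

Let $L=qn$, where $q$ is a large integer. Let $U$ be uniform in $Q_n$ and
independent of the path, and let $a_j$ be the point of the grid $U+D_n\Z^r$ lying
in $s_{jL}+Q_n$. For each $j$, the vector $a_j-s_{jL}$ is uniform in $Q_n$ and
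independent of the path. Call $j$ \emph{good} if
$$
\G z_0e^{a_j}\in E\qquad\text{and}\qquad
\dep(s_{jL+i}-s_{jL})\ge\tfrac i2\dep(\la)\quad\text{for all }i\ge L\;.
$$
By \eqref{eq:shift} the first condition has probability $p$. Fix $q$,
independently of $n$, so that the second fails with probability at most $e^{-n}$
and implies $\dep(a_{j'}-a_j)\ge C_1n$ for all $j'>j$. Each index is then good
with probability at least $p/2$. So with probability at least $p/4$ there are at
least $I=\lceil pJ/4\rceil$ good indices in $[0,J)$.

Let $J\to\infty$ with $n$ and $E$ fixed. By \eqref{eq:gauss}, the expectation of
$\|D_n^{-1}s_L\|_1$ is bounded independently of $n$. By the ergodic theorem,
\eqref{eq:tail} and \eqref{eq:gauss}, with probability tending to $1$,
\begin{gather*}
\sum_{j<J}\|D_n^{-1}(a_{j+1}-a_j)\|_1\le CJ\;,\\
|z_0|+|z_{JL}|+\max_{0\le i\le JL}|s_i-i\la|\le J^{2/3}\;.
\end{gather*}
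Fix a value of $U$ for which these events and the existence of $I$ good indices
hold together with probability at least $p/8$. We count the values of $x_{JL}$ on
the resulting set of paths.

Let $j_1<\dots<j_I$ be the first $I$ good indices, put $j_0=0$, $j_{I+1}=J$, and
let $\Delta_i=a_{j_{i+1}}-a_{j_i}$. The vectors $D_n^{-1}\Delta_i$ form a point
of $\Z^{r(I+1)}$ of $\ell^1$-norm at most $CJ\le CI/p$. Hence there are at most
$(C/p)^{r(I+1)}$ choices for them. Choose a representative of $z_0$ in $G$, and
write $z_0e^{a_{j_i}}\in\g_ig_iV_\rho$ with $\g_i\in\G$ and $g_i\in Y$. There are
$(\#Y)^I$ choices for the $g_i$. Given these data, \eqref{eq:link} leaves at most
$C\rho^de^{\tau(\Delta_i)}$ choices for $\g_i^{-1}\g_{i+1}$, $1\le i<I$. The
Cartan projections of $\g_1$ and $\g_I^{-1}x_{JL}$ are $\Delta_0+o(J)$ and
$\Delta_I+o(J)$, so \eqref{eq:count} bounds the choices for these two elements.
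Since $\sum\Delta_i=JL\la+o(J)$, the number of values of $x_{JL}$ is at most
$$
e^{JL\tau(\la)+o(J)}\Big(Cp^{-r}m\big(E^{(n)}\big)\Big)^I\;,
$$
with $C$ independent of $n$ and $E$. This number is at least $e^{JLh-o(J)}$. As
$h=\tau(\la)$ and $I\ge pJ/4$, we conclude that $Cp^{-r}m(E^{(n)})\ge1$.
\end{proof}

\begin{cor}\label{cor:L2}
Let $\mu$ be extremal. For each $q\ge1$ there is $C_q$ such that every test
function $F$ of complexity at most $qn$ satisfies
$$
\frac1{|Q_{4n}|}\int_{Q_{4n}}\E F(z_0e^a)^2\,da\le C_q\|F\|_{L^{4r}(m)}^2+C_qe^{-n}\;.
$$
\end{cor}

\begin{proof}
Let $n'$ be a large multiple of $n$. The box $Q_{4n}$ occupies a fixed proportion
of $Q_{n'}$, and $\P(\G z_0e^a\notin X_{n'})\le Ce^{-cn'}$ for $a\in Q_{4n}$. For
$v\ge e^{-n}$, the $e^{-n'}$-neighbourhood of $\{|F|>v\}\cap X_{n'}$ lies in
$\{|F|>v/2\}$. By Theorem~\ref{th:rare} and Chebyshev's inequality, the average
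over $Q_{4n}$ of $\P(|F(z_0e^a)|>v)$ is at most
$C\min\{1,(\|F\|_{4r}/v)^4\}+Ce^{-cn'}$. Integrate against $2v\,dv$ up to
$v=e^{qn}$.
\end{proof}

\begin{cor}\label{cor:flat}
Let $\mu_0$ be extremal. Then $\dim\nu_0=\dim\B$. Moreover, for each $\theta>0$,
all $\mu$ sufficiently near $\mu_0$ satisfy
\begin{equation}\label{eq:flat}
\nu(E)\le C_\theta e^{\theta n}\Big(\Leb\big(E^{(n)}\big)^{1/r}+e^{-n}\Big)\;,
\qquad E\subset\B,\ n\ge1\;,
\end{equation}
and the same holds for $\ch\nu$.
\end{cor}

\begin{proof}
Take first $\mu=\mu_0$. Apply Theorem~\ref{th:rare}, with a large multiple $n'$
of $n$ in place of $n$, to
$$
\widetilde E=\{\G yue^a:\ y\in K,\ yP\in E,\ u\in N,\ |u|\le R_0,\ a\in Q_n\}\;.
$$
By \eqref{eq:tail} the left-hand side there is at least $c\nu_0(E)$. The Haar
measure of $G$ is $dy\,du\,da$ in these coordinates, so
$m(\widetilde E^{(n')})\le Cn^r\Leb(E^{(n)})$. Thus
$$
\nu_0(E)\le Cn\Leb\big(E^{(n)}\big)^{1/r}+Ce^{-n}\;.
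$$
Lemma~\ref{lem:pert} now gives \eqref{eq:flat}, and time reversal gives it for
$\ch\nu$. A set of dimension less than $\dim\B-\e$ is contained, for every $n_0$,
in a union $\bigcup_{n\ge n_0}E_n$, where $E_n$ consists of at most
$e^{n(\dim\B-\e)}$ balls of radius $e^{-n}$. By the last inequality such a set is
$\nu_0$-null.
\end{proof}

\section{Equidistribution away from the path}\label{sec:equi}

\conv{In this section and the next, $\mu$ ranges over a sufficiently small
neighbourhood of an extremal measure $\mu_0$. The constants are uniform in $\mu$
and do not depend on the test functions.}

For a test function $\f$ and $a\in\af$ put
$$
\Phi_a(\eta)=\int\f^\circ\big(z(\xi,\eta)e^a\big)\,d\ch\nu(\xi)\;.
$$
By \eqref{eq:shift} and the independence of $\xi_{-n}$ from $\F_{-n}$,
\begin{equation}\label{eq:cond}
\E\big[\f^\circ(z_0e^b)\,\big|\,\F_{-n}\big]=\Phi_{b-s_{-n}}(\eta_{-n})\;,\qquad n\ge0\;.
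\end{equation}
We first estimate $\Phi_a$ when $a$ is long and lies just outside the positive
chamber.

\begin{lem}\label{lem:wall}
There is $L_0\ge1$ with the following property. Let $\f$ have complexity at most
$k$, let $t\ge1$, and suppose that $-3t\le\dep(a)\le-t$ and $|a|\ge L_0t$. Then
$$
\int\Phi_a^2\,d\Leb\le e^{Ck-ct}\;,
$$
and $|\Phi_a(\eta)-\Phi_a(\eta')|\le e^{Ck-ct}$ whenever
$d(\eta,\eta')\le e^{-C|a|}$.
\end{lem}

\begin{proof}
Since $|\Phi_a|\le2e^k$, we may assume that $t$ is large and $k\le t$. For the
second assertion, discard the $\xi$ with $|z(\xi,\eta)|>t$ by \eqref{eq:tail},
and use the Lipschitz bound for the frame on the rest.

For $g\in\mathcal O$ let $u=u(g,\xi)\in N$ be defined by $uP^-=g^{-1}\xi$. By
\eqref{eq:equiv},
$$
z(\xi,gP)e^a=ge^a\,v(g,\xi)\;,\qquad v(g,\xi)=e^{-a}ue^a\,e^{-\sigma(g,P)}\;.
$$
Let $R=c_0t$ with $c_0$ small, let $\vartheta(u)=\min\{1,(R+1-|u|)_+\}$, and put
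$$
F(g,x)=\int\vartheta(u(g,\xi))\,\f^\circ\big(x\,v(g,\xi)\big)\,d\ch\nu(\xi)\;.
$$
By \eqref{eq:tail}, $|\Phi_a(gP)-F(g,\G ge^a)|\le Ce^{k-cR}$. Because
$\dep(a)\ge-3t$, on the support of $\vartheta$ we have $|v|\le Ct$, and $v$ is
$e^{Ct}$-Lipschitz in $g$. These bounds do not involve $|a|$. The projection of
the Haar measure of $\mathcal O$ to $\B$ is a multiple of $\Leb$, so
Lemma~\ref{lem:two} applied to $F^2$ gives
$$
\int\Phi_a^2\,d\Leb\le C\sup_gm\big(F(g,\cdot)^2\big)+e^{Ct-c|a|}+Ce^{2k-2cR}\;.
$$
Choose $L_0$ so that the middle term is at most $e^{-t}$. By
Theorem~\ref{th:mix},
$$
m\big(F(g,\cdot)^2\big)\le e^{Ck}\iint\vartheta(u)\vartheta(u')\,
e^{-c|e^{-a}u^{-1}u'e^a|}\,d\ch\nu(\xi)\,d\ch\nu(\xi')\;,
$$
where $u'=u(g,\xi')$.

Take a simple root $\alpha$ with $\alpha(a)\le-t$, and let $\pr$ be the
homomorphism from $N$ onto its root space given by the $\alpha$-component of the
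logarithm. Then
$$
\pr(e^{-a}u^{-1}u'e^a)=e^{-\alpha(a)}(\pr u'-\pr u)\;.
$$
The integrand is therefore at most $Ce^{-ct}$ unless
$\|\pr u'-\pr u\|\le e^{-t/2}$. For fixed $g$ and $\xi$, consider the set of
$\xi'$ satisfying this inequality and $|u'|\le R+1$. Its $e^{-t}$-neighbourhood
has Lebesgue measure at most $e^{CR-t/2}\le e^{-t/4}$, provided $c_0$ is small.
By \eqref{eq:flat} with $\theta=1/(8r)$, its $\ch\nu$-measure is at most
$Ce^{-t/(8r)}$.
\end{proof}

Call a vector $b\in\af$ \emph{$\delta$-transversal} if
$$
\dep(b)\le-\delta|b|\qquad\text{and}\qquad\dist(b,\R\la)\ge\delta|b|\;.
$$

\begin{thm}\label{th:equi}
Fix $\delta>0$. Let $\f,\f'$ be test functions of complexity at most $k$, and let
either $\psi=\f$, or $\psi(x)=\f^\circ(x)\f'^\circ(xe^a)$ with
$\dep(a)\ge\delta|a|$. Then for every $\delta$-transversal $b$
$$
\E\Big|\E\big[\psi^\circ(z_0e^b)\,\big|\,\F_0\big]\Big|\le e^{Ck-c|b|}\;.
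$$
The constants and the neighbourhood of $\mu_0$ depend on $\delta$, but not on $a$.
\end{thm}

\begin{proof}
We may assume that $|b|$ is large. Fix a small $\e>0$ and put $t=\e|b|$. Let $n$
be the least positive integer with $\dep(b+n\la)\ge-2t$. Then $n\le C|b|$,
$\dep(b+n\la)=-2t+O(1)$ and $|b+n\la|\ge\delta|b|$. By \eqref{eq:gauss}, outside
an event of probability $Ce^{-c\e^2|b|}$ the vector $b-s_{-n}$ belongs to
$$
\mathcal D=\{a':\ -3t\le\dep(a')\le-t,\ \ L_0t\le|a'|\le C|b|\}\;.
$$
Write the bounds of Lemma~\ref{lem:wall} as $e^{C_1k-c_1t}$ with $C_1\ge1$. Put
$c_2=c_1/(2r+4)$ and
$$
E=\Big\{\eta:\sup_{a'\in\mathcal D}|\Phi_{a'}(\eta)|>3e^{C_1k-c_2t}\Big\}\;.
$$
Let $n'=\lceil C|b|\rceil$ with $C$ large. The function $\Phi_{a'}$ is
$e^k$-Lipschitz in $a'$. By the second assertion of the lemma, at each point of
$E^{(n')}$ we therefore have $|\Phi_{a'}|\ge e^{-c_2t}$ for some $a'$ from a
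fixed $e^{-c_2t}$-net in $\mathcal D$. By Chebyshev's inequality,
$$
\Leb\big(E^{(n')}\big)\le C|b|^re^{C_1k-c_1t/2}\;.
$$
Now \eqref{eq:flat}, with $\theta$ small in terms of $\e$, gives
$\nu(E)\le e^{Ck-c|b|}$. In view of \eqref{eq:cond} we have proved the following,
with constants depending on $\e$. There is an event $\mathcal G\in\F_{-n}$ of
probability at least $1-e^{Ck-c|b|}$ on which
\begin{equation}\label{eq:good}
\dep(b-s_{-n})\ge-3\e|b|\;,\qquad
\big|\E[\f^\circ(z_0e^b)\,|\,\F_{-n}]\big|\le e^{Ck-c|b|}\;.
\end{equation}
As $\F_0\subset\F_{-n}$, this settles the case $\psi=\f$.

In the second case $\psi$ has complexity at most $C(k+|a|)$. The first case thus
gives the result when $|b|\ge C_2(k+|a|)$ for a suitable $C_2$. The result is
trivial when $|b|\le2C_2k$, so we may assume that $|b|\le2C_2|a|$. Use
\eqref{eq:good} with $\e$ so small that $6C_2\e\le\delta/2$. On $\mathcal G$ we
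then have $\dep(a+b-s_{-n})\ge\delta|a|/2$. By \eqref{eq:shift},
\eqref{eq:forget} and \eqref{eq:tail}, replacing the factor
$\f'^\circ(z_0e^{a+b})$ on $\mathcal G$ by the $\F_{-n}$-measurable variable
$\f'^\circ(y_{-n}e^{a+b-s_{-n}})$ costs at most $e^{Ck-c|a|}$ in $L^1$. Also
$|m(\psi)|\le e^{Ck-c|a|}$ by Theorem~\ref{th:mix}. The assertion now follows
from \eqref{eq:good}.
\end{proof}

\section{The bias}\label{sec:bias}

We cut the flat into slabs parallel to $H$, one for each step of the walk. The
signed indicator of the first slab is
$$
\chi(b)=\one\{\tau(b)\ge0\}-\one\{\tau(b)\ge\tau(s_1)\}\;.
$$
It is $\F_0$-measurable and vanishes outside a fixed set $\Sigma=\{|\tau|\le C\}$.
By \eqref{eq:neg} there is $\delta>0$ such that all sufficiently long vectors of
$\Sigma$ are $\delta$-transversal. Theorem~\ref{th:equi} thus gives
\begin{equation}\label{eq:slab}
\|\Phi_b(\eta_0)\|_{L^2(\P)}\le e^{Ck-c|b|}\;,\qquad b\in\Sigma\;.
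\end{equation}

\begin{defn}
For a test function $\f$ put $\beta_\f=\int\chi(b)\Phi_b(\eta_0)\,db\in L^2(\P)$.
The \emph{bias} of $\f$ is
$$
B(\f)=\E\beta_\f=\int\E\big[\chi(b)\,\f^\circ(z_0e^b)\big]\,db\;.
$$
The bias of the reversed walk is denoted by $\ch B$.
\end{defn}

The sum of the functions $(\chi\circ T^i)(a-s_i)$ over $-L\le i<0$ telescopes to
$$
\chi_L(a)=\one\{\tau(a)\ge\tau(s_{-L})\}-\one\{\tau(a)\ge0\}\;.
$$
For $i<0$ the vector $s_i$ is $\F_i$-measurable. Conditioning the $i$-th term on
$\F_i$, we obtain for every bounded compactly supported function $w$ on $\af$
\begin{multline}\label{eq:sum}
\E\int\chi_L(a)w(a)\f^\circ(z_0e^a)\,da\\
=\sum_{i=-L}^{-1}\E\int w(s_i+b)\,(\chi\circ T^i)(b)\,\Phi_b(\eta_i)\,db\;.
\end{multline}

\begin{prop}\label{pr:anal}
For all test functions $\f$, the functions $\mu\mapsto B(\f)$ are real-analytic
on a common neighbourhood of $\mu_0$.
\end{prop}

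\begin{proof}
Restricting the integral defining $B(\f)$ to $|b|\le n$ changes it by at most
$e^{Ck-cn}$. The frame $z_0$ and the vector $s_1$ are functions of
$(\xi_0,h_1,\eta_1)$. Replace $\xi_0$ by $x_{-qn}P^-$ and $\eta_1$ by
$h_2\cdots h_{qn}P$, and set the integrand to zero if the new frame is undefined.
By \eqref{eq:contr}, its reversed version and \eqref{eq:tail}, outside an event
of probability $Ce^{-cn}$ we have $|z_0|\le n$ and the flags move by at most
$Ce^{-cqn}$. For $q$ large, this second change also costs at most $e^{Ck-cn}$.

The result is a polynomial $p_n$ in the weights of $\mu$, of degree at most
$2qn$. On a real cube about $\mu_0$ we have $|p_{n+1}-p_n|\le e^{Ck-cn}$. By
Bernstein's inequality, a polynomial of degree $j$ bounded by $1$ on a cube is
bounded by $e^{\theta j}$ on a complex neighbourhood of the cube depending only
on $\theta>0$. So $p_n$ converges uniformly on a complex neighbourhood which does
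not depend on $\f$.
\end{proof}

\begin{prop}\label{pr:zero}
Suppose that $B=0$. Then every test function $\f\ge0$ of complexity at most $k$
satisfies
\begin{equation}\label{eq:poly}
\E\int_{|a|\le k}\f(z_0e^a)\,da\le Ck^rm(\f)+Ce^{-k}\;,
\end{equation}
and $\pi(g)\le e^{-\tau(\ell(g))}$ for every $g\in\G$.
\end{prop}

\begin{proof}
Let $L=\lceil qk\rceil$ with $q$ large. Let $w$ be the indicator of a ball of
radius $CL$ which contains $s_i+b$ whenever $-2L\le i\le0$ and $|b|\le L$. Apply
\eqref{eq:sum} with $2L$ steps. By \eqref{eq:slab} its right-hand side differs
from $2LB(\f)=0$ by at most $Le^{Ck-cL}$. Outside an event of probability
$Ce^{-cL}$, the function $\chi_{2L}w$ is non-negative and equals $1$ on the ball
of radius $k$ about $s_{-L}$. Hence, by \eqref{eq:shift},
$$
\E\int_{|a|\le k}\f(z_{-L}e^a)\,da\le CL^rm(\f)+L^re^{Ck-cL}\;.
$$
This proves \eqref{eq:poly}, since $z_{-L}$ has the same law as $z_0$.

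Given $g\in\G$, let $E\subset X$ consist of the points $\G yue^a$ with $y\in K$,
$yP\in O_g$, $u\in N$, $|u|\le R_0$ and $|a|\le1$. Apply \eqref{eq:poly} to
$\f=(1-e^k\dist(\cdot,E))_+$, where $k=C(1+|g|)$ with $C$ large. By
\eqref{eq:tail} and \eqref{eq:shadow} we obtain
$$
\nu(O_g)\le C(1+|g|)^re^{-\tau(\kappa(g))}\;.
$$
The strong Markov property gives $\nu\ge\pi(g)\,g\nu$ and $\pi(g^j)\ge\pi(g)^j$.
Thus $\pi(g)^j\le2\nu(O_{g^j})$. Take $j$-th roots and let $j\to\infty$.
\end{proof}

\section{Rigidity in rank at most three}\label{sec:low}

\conv{For the rest of the paper $r\le3$.}

\begin{thm}\label{th:vanish}
If $\mu$ is extremal, then $B=0$ or $\ch B=0$.
\end{thm}

We divide the proof into three claims. In them, $O(\cdot)$ and $o(\cdot)$ refer
to $n\to\infty$ and may depend on the test functions. Put
\begin{gather*}
F_n^\pm\f(x)=|Q_n|^{-1/2}\int_{Q_n}\f^\circ\big(xe^{a\pm4n\la}\big)\,da\;,\\
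W_n^\pm\f(x)=\frac1{|Q_n|}\int_{Q_n}F_n^\pm\f(xe^a)\,da
=\int w_n^\pm(a)\,\f^\circ(xe^a)\,da\;.
\end{gather*}
Here $w_n^\pm(a)=|Q_n|^{-1/2}\Lambda(D_n^{-1}(a\mp4n\la))$ with
$\Lambda(v)=\prod_i(1-|v_i|)_+$. Thus $\|w_n^\pm\|_2\le1$, and
$\pm\tau(a)/\tau(\la)\in[3n,5n]$ on the support of $w_n^\pm$. Put also
$$
V(\f)=\int_\af\Big|\int_X\f^\circ(x)\f^\circ(xe^a)\,dm(x)\Big|\,da\;.
$$

\begin{claim}\label{cl:var}
There is a constant $C$, independent of $\f$, such that
$$
\limsup_{n\to\infty}\E\big(W_n^\pm\f(z_0)\big)^2\le CV(\f)\;.
$$
Moreover, $\sup_{|b|\le n^{1/4}}|W_n^\pm\f(z_0e^b)-W_n^\pm\f(z_0)|\to0$ in
$L^2(\P)$.
\end{claim}

\begin{proof}
With respect to $m$, the function $F_n^\pm\f$ has mean zero and variance at most
$V(\f)$. By Lemma~\ref{lem:cum} its cumulant of order $p\ge3$ is
$O(|Q_n|^{1-p/2})=o(1)$. Hence $\limsup\|F_n^\pm\f\|_{4r}^2\le CV(\f)$. For large
$n$ its complexity is at most $qn$, with $q$ independent of $\f$. Let $Z_n$ be
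the average of $F_n^\pm\f(z_0e^a)^2$ over $a\in Q_{4n}$. By
Corollary~\ref{cor:L2}, $\limsup\E Z_n\le CV(\f)$.

By the Cauchy--Schwarz inequality, $W_n^\pm\f(z_0)^2\le CZ_n$. For
$|b|\le n^{1/4}$ and large $n$, the symmetric difference of $Q_n$ and $b+Q_n$
lies in $Q_{4n}$ and has volume at most $Cn^{-1/4}|Q_n|$. The square of the
supremum in the claim is therefore at most $Cn^{-1/4}Z_n$.
\end{proof}

\begin{claim}\label{cl:mean}
There are numbers $c_n,\ch c_n\in[c,C]$, independent of $\f$, such that
\begin{align*}
\E W_n^-\f(z_0)&=n^{(3-r)/4}\big(c_nB(\f)+o(1)\big)\;,\\
\E W_n^+\f(z_0)&=n^{(3-r)/4}\big(\ch c_n\ch B(\f)+o(1)\big)\;.
\end{align*}
\end{claim}

\begin{proof}
Use \eqref{eq:sum} with $L=6n$ and $w=w_n^-$. Outside an exponentially unlikely
event, $\chi_L=1$ on the support of $w$. The function $|Q_n|^{1/2}w$ is bounded
by $1$ and is $Cn^{-1/2}$-Lipschitz. By \eqref{eq:slab},
$$
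\E W_n^-\f(z_0)=\sum_{i=-6n}^{-1}\E\big[w(s_i)\,\beta_\f\circ T^i\big]
+O\big(n^{1/2}|Q_n|^{-1/2}\big)\;.
$$
On a block of indices of fixed length, $|Q_n|^{1/2}w(s_i)$ is constant up to
$O(n^{-1/2})$. Taking long blocks and applying the $L^1$ ergodic theorem, we can
replace $\beta_\f\circ T^i$ by $B(\f)$ at the cost of $o(n|Q_n|^{-1/2})$. By
\eqref{eq:box}, the sum $\sum_i\E w(s_i)$ is comparable with $n|Q_n|^{-1/2}$,
that is, with $n^{(3-r)/4}$. This proves the first formula.

Its reversed version is the second formula with $\ch z_0$ in place of $z_0$. The
difference is $o(1)$ by \eqref{eq:rev}, \eqref{eq:tail} and Claim~\ref{cl:var}.
\end{proof}

If $r\le2$, these two claims already give $B=0$. If $r=3$, they give
\begin{equation}\label{eq:BV}
B(\psi)^2\le CV(\psi)\qquad\text{for every test function }\psi\;.
\end{equation}
We shall apply this inequality to quadratic expressions.

\begin{claim}\label{cl:prod}
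Let $r=3$, let $\f,\f'$ be test functions, and put $\psi_n=\f^\circ\cdot W_n^+\f'$.
Then $B(\psi_n)=\ch c_nB(\f)\ch B(\f')+o(1)$.
\end{claim}

\begin{proof}
The function $\psi_n$ is an integral, of total mass $O(n)$, of products
$\f^\circ(x)\f'^\circ(xe^a)$ with $cn\le\dep(a)$ and $|a|\le Cn$. By
Theorem~\ref{th:equi} the vectors with $|b|\ge\log^2n$ contribute $o(1)$ to
$B(\psi_n)$. Also $m(\psi_n)=O(e^{-cn})$. For $|b|\le\log^2n$, the variable
$W_n^+\f'(z_0e^b)$ is within $O(e^{-cn})$ in $L^1$ of an $\F_0$-measurable one,
by \eqref{eq:forget} and \eqref{eq:tail}. Put $Y_n=W_n^+\f'(z_0)$, and let $\Phi$
be associated with $\f$. Then
\begin{align*}
B(\psi_n)&=\int_{|b|\le\log^2n}\E\big[\chi(b)\Phi_b(\eta_0)\,W_n^+\f'(z_0e^b)\big]\,db+o(1)\\
&=\E[\beta_\f Y_n]+o(1)\;,
\end{align*}
where the last step uses \eqref{eq:slab} and Claim~\ref{cl:var}.

Since $Y_n\circ T=W_n^+\f'(z_0e^{s_1})$, the same claim shows that $Y_n$ is
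bounded in $L^2$ and that $Y_n\circ T-Y_n\to0$ in $L^2$. So $\beta_\f$ can be
replaced by its ergodic average of any fixed length. By the mean ergodic theorem,
$\E[\beta_\f Y_n]=B(\f)\E Y_n+o(1)$. It remains to use Claim~\ref{cl:mean}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:vanish}]
Only the case $r=3$ remains. Fix $\f,\f'$ and $J\ge1$. Put
$\psi=\sum_{j=1}^J\psi_{2^jn}$ and $w=\sum_{j=1}^Jw_{2^jn}^+$. The summands of
$w$ have disjoint supports, so $\|w\|_2^2\le J$ and $\|w\|_\infty\le C$.

The covariance of $\f^\circ(x)\f'^\circ(xe^b)$ and
$\f^\circ(xe^a)\f'^\circ(xe^{a+b'})$ is the sum of a fourth cumulant and two
products of covariances. By Lemma~\ref{lem:cum} it is at most a constant times
$$
e^{-c(|a|+|b|+|b'|)}+e^{-c|a|-c|a+b'-b|}+e^{-c|a+b'|-c|a-b|}\;.
$$
Integrating against $w(b)w(b')\,db\,db'\,da$ and using Young's inequality, we
find that $V(\psi)\le C'J$, with $C'$ independent of $J$ and $n$. Let
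$n\to\infty$ in \eqref{eq:BV}. Claim~\ref{cl:prod} gives
$J^2B(\f)^2\ch B(\f')^2\le C''J$. As $J$ is arbitrary, $B(\f)\ch B(\f')=0$ for
all $\f$ and $\f'$.
\end{proof}

We call a closed subset of the open simplex of measures with support $S$
\emph{analytic} if it is locally the common zero set of a family of real-analytic
functions.

\begin{thm}\label{th:rigid}
The following conditions are equivalent: \emph{(a)} $\dim\nu=\dim\B$;
\emph{(b)} $\mu$ is extremal; \emph{(c)} $\pi(g)\le e^{-\tau(\ell(g))}$ for all
$g\in\G$. The measures with a given support which satisfy them form an analytic
set.
\end{thm}

\begin{proof}
Conditions (a) and (b) are equivalent by Proposition~\ref{pr:drop} and
Corollary~\ref{cor:flat}. Condition (c) implies (b), because
$\mu^{*n}(x_n)\le\pi(x_n)$ and $\ell(x_n)/n\to\la$. Next, (c) is invariant under
time reversal, since $\pi(g)=\sum_n\mu^{*n}(g)/\sum_n\mu^{*n}(e)$ and
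$\tau(\ell(g^{-1}))=\tau(\ell(g))$. So (b) implies (c) by
Theorem~\ref{th:vanish} and Proposition~\ref{pr:zero}.

The number $\pi(g)$ is an increasing limit of polynomials in $\mu$, so (c) is a
closed condition. By the same two results, a measure $\mu$ near an extremal
measure $\mu_0$ satisfies (c) if and only if $B(\f)\ch B(\f')=0$ for all
$\f,\f'$. These equations are analytic by Proposition~\ref{pr:anal}.
\end{proof}

\begin{proof}[Proof of part \emph{(ii)} of the Main Theorem]
The interior of an analytic set is closed. Hence an analytic subset of a
connected manifold is either the whole manifold, or is nowhere dense and of
measure zero. It therefore suffices to find one measure with support $S$
violating (c).

Let $g\in S$ have infinite order. Elements of a cocompact lattice are semisimple,
so $\ell(g)\ne0$ and $e^{-\tau(\ell(g))}<1$. Any $\mu$ with $\mu(g)$ close to $1$
violates (c). In the symmetric case take $\mu$ close to
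$\frac12(\delta_g+\delta_{g^{-1}})$. Then $\pi(g)$ is close to $1$, because the
simple random walk on $\Z$ is recurrent.
\end{proof}

\section{Cusps}\label{sec:cusp}

By Proposition~\ref{pr:drop}, part (i) of the Main Theorem follows from

\begin{thm}\label{th:cusp}
If $\G$ is not cocompact, then $\mu$ is not extremal.
\end{thm}

\conv{Suppose, to the contrary, that $\G$ is not cocompact and $\mu$ is extremal.
By Theorem~\ref{th:vanish} we may assume, reversing time if necessary, that $B=0$.}

\subsection{The obstacle}
For a large integer $t$ choose $g_t\in G$ with
$|g_t|=\min_{\g\in\G}|\g g_t|=(|\la|+1)t$, and put
$$
\f_{t,R}(\G g)=\sum_{\g\in\G}\big(R-|g_t^{-1}\g g|\big)_+\;.
$$
For fixed $R$ this is a test function of complexity $O(t)$ whose integral does
not depend on $t$. It vanishes on $X_{(|\la|+1)t-R}$, and
$\f_{t,R}(x)\le\f_{t,R+|g|}(xg)$.

Let $\ch y_n\in K/M$ be defined by $\ch y_nP^-=\xi_n$. For fixed $R$ and $q$,
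\begin{equation}\label{eq:mass}
\E\int_{a\in\af_+,\ |a|\le qt}
\big(\f_{t,R}(y_0e^a)+\f_{t,R}(\ch y_0e^{-a})\big)\,da=O(t^r)\;.
\end{equation}
Indeed, given either one of the limit flags, $|z_0|\le R_0$ with probability at
least $1/2$. In that case $y_0e^a$ and $\ch y_0e^{-a}$ are at bounded distance
from $z_0e^a$ and $z_0e^{-a}$, respectively, and \eqref{eq:poly} applies with a
larger $R$. Note that \eqref{eq:mass} is invariant under time reversal.

Fix $\delta\in(0,\frac1{10})$ such that $\dep(\la+b)\ge\frac12\dep(\la)$ for
$|b|\le10\delta$. Fix a smooth probability density $\vartheta$ on $\af$ supported
in $\{|a|\le\delta\}$, and put
$$
f(x)=\frac1{m(\f_{t,1})}\int\vartheta(a)\,\f_{t,1}(xe^{ta})\,da\;.
$$
Then $f\ge0$, $m(f)=1$, and $f$ has complexity at most $C_0t$. We shall place this
obstacle near the points $\pm Dt\la$ of the flat, where $D$ is a large fixed
integer. Below, $C$ and $c$ do not depend on $D$, whereas $O(\cdot)$ and
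$o(\cdot)$ refer to $t\to\infty$ and may depend on $D$.

Let $L=\lfloor\sqrt t\rfloor$. For $b\in\af$ with $|b|\le5\delta D$ put
$$
\Psi^+(b)=f\big(y_Le^{t(D\la+b)}\big)\;,\qquad
\Psi^-(b)=f\big(\ch y_{-L}e^{t(-D\la+b)}\big)\;.
$$
These random functions depend only on $\eta_L$ and on $\xi_{-L}$, respectively,
so they are independent. By \eqref{eq:mass} and the smoothness of $\vartheta$,
the function $\Psi^\pm$ and its gradient are bounded by a random variable
$\Omega^\pm\ge1$ which depends on the same flag and has $\E\Omega^\pm=O(1)$.
Passing to a subsequence of the integers $t$, we may assume that
$$
\E\Psi^\pm-1\longrightarrow u^\pm\qquad\text{uniformly on }\{|b|\le5\delta D\}\;.
$$
The continuous functions $u^\pm$ are the \emph{wake profiles}.

\begin{claim}\label{cl:comp}
Put $\e_t=\min\{1,(L+|z_0|)/t\}$. If $D$ is large, then outside an event
$\mathcal N$ of probability $O(e^{-(2C_0+1)t})$,
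$$
f\big(ze^{t(\pm D\la+b)}\big)=\Psi^\pm(b)+O(\e_t\Omega^\pm)
\qquad\text{for }z\in\{z_0,\ch z_0\},\ |b|\le4\delta D\;.
$$
Moreover, uniformly in the values of $\xi_{-L}$ and $\eta_L$,
$$
\E[\e_t\,|\,\xi_{-L},\eta_L]\to0\;,\qquad
\E[\tau(s_1)\,|\,\xi_{-L},\eta_L]\to\tau(\la)\;.
$$
\end{claim}

\begin{proof}
Let $\mathcal N$ be the event that one of $|z_0|$, $|z_L|$, $|z_{-L}|$ exceeds
$c_1Dt$, where $c_1$ is a small constant. By \eqref{eq:tail} it has the required
probability if $D$ is large. Use \eqref{eq:shift}, its reversed version and
\eqref{eq:rev} to pass from $z$ to the frame at time $L$ (for the sign $+$), or
to the reversed frame at time $-L$ (for the sign $-$). This shifts $b$ by at most
$C(L+|z_0|)/t$, which is less than $\delta D$ outside $\mathcal N$. By
\eqref{eq:forget} and its reversed version, replacing the new frame by $y_L$ or
$\ch y_{-L}$ then changes the value of $f$ by at most
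$$
C\exp\big(C_0t+Cc_1Dt-\tfrac12Dt\dep(\la)\big)=O(e^{-t})\;.
$$
The first assertion follows from the bound on the gradient of $\Psi^\pm$.

Now fix all the increments except $h_1,\dots,h_L$. By \eqref{eq:contr}, with
probability $1-o(1)$ the flag $\eta_0=x_L\eta_L$ is within $e^{-cL}$ of
$x_L\zeta$, where $\zeta$ is an independent flag with law $\nu$. The flag
$x_L\zeta$ has law $\nu$. By \eqref{eq:tail} and the Lipschitz bound for frames,
$|z_0|\le\sqrt L$ with probability $1-o(1)$, uniformly in the fixed increments.
The same comparison for $\eta_1$ gives the assertion about
$s_1=\sigma(h_1,\eta_1)$.
\end{proof}

Since $f\le e^{C_0t}$, the event $\mathcal N$ contributes only $O(e^{-t})$ to the
expectation of a product of at most two values of $f$. In particular,
\begin{equation}\label{eq:profile}
\E f^\circ\big(ze^{t(\pm D\la+b)}\big)\to u^\pm(b)\;,\qquad
z\in\{z_0,\ch z_0\}\;,\quad|b|\le4\delta D\;.
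\end{equation}

\subsection{The wake profiles}

\begin{claim}\label{cl:dead}
$u^+(0)=u^-(0)=-1$.
\end{claim}

\begin{proof}
The argument uses $B=0$ only through \eqref{eq:mass}, so by time reversal it is
enough to treat $u^+$. By \eqref{eq:profile} it suffices to show that
$\E\f_{t,1}(z_0e^a)\to0$ uniformly for $|a-Dt\la|\le\delta t$.

Fix a small $\e\in(0,\delta)$. Call an integer $n\in[0,(D-1)t]$ a \emph{deviation
time} if $|z_n|\ge\e t$ or $|s_n-n\la|\ge\e t$. The estimates \eqref{eq:tail} and
\eqref{eq:gauss} are uniform in the flag, so for some $c_D>0$
\begin{equation}\label{eq:dev}
\P\big(n\text{ is a deviation time}\,\big|\,\eta_n\big)\le Ce^{-c_Dt}\;.
\end{equation}
If $n=(D-1)t$ is not a deviation time, then
$|z_ne^{a-s_n}|\le(|\la|+3\delta)t$, and $\f_{t,1}(z_0e^a)=0$ by
\eqref{eq:shift}.

Otherwise let $n$ be the first deviation time. The steps of the walk are bounded,
so $|s_n-n\la|\le\e t+C$, and hence $\dep(a-s_n)\ge\frac12(Dt-n)\dep(\la)$. If
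$n\ge1$, then also $|z_n|\le\e t+C$. If $n=0$, then $|z_n|\le c_1Dt$ outside
$\mathcal N$. In both cases \eqref{eq:forget} shows that $z_ne^{a-s_n}$ is at
distance $o(1)$ from $y_ne^{a-s_n}$. Therefore, with $q$ depending on $D$,
$$
\f_{t,1}(z_0e^a)\le C\,\Xi(\eta_n)\;,\qquad
\Xi(\eta_n)=\int_{a'\in\af_+,\ |a'|\le qt}\f_{t,3}(y_ne^{a'})\,da'\;.
$$
Sum over the possible values of $n$, and use \eqref{eq:dev} and \eqref{eq:mass}.
We obtain $\E\f_{t,1}(z_0e^a)=O(t^{r+1}e^{-c_Dt})+O(e^{-t})$.
\end{proof}

By \eqref{eq:neg} there is $\delta'>0$, independent of $D$, such that for large
$t$ the vector
\begin{equation}\label{eq:trans}
t(-D\la+b)+\iota\la\;,\qquad b\in H\;,\quad|b|\ge\delta D\;,\quad|\iota|\le C\;,
\end{equation}
is $\delta'$-transversal. Its length is at least $ct(D+|b|)$.

\begin{claim}\label{cl:supp}
If $D$ is large, then $u^\pm(b)=0$ for $b\in H$ with $\delta D\le|b|\le4\delta D$.
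\end{claim}

\begin{proof}
By Theorem~\ref{th:equi}, $|\E f^\circ(z_0e^{t(-D\la+b)})|\le e^{CC_0t-cDt}$,
which tends to zero. The reversed theorem gives the same bound for
$\E f^\circ(\ch z_0e^{t(D\la+b)})$. Apply \eqref{eq:profile}.
\end{proof}

From now on we regard $u^\pm$ as continuous functions on $H$ which vanish outside
the ball of radius $\delta D$. If $r=1$, then $H=\{0\}$, and integration over $H$
means evaluation at $0$.

\begin{claim}\label{cl:conv}
If $D$ is large, then $\int_Hu^-(b)\,u^+(b+v)\,db=0$ for every $v\in H$.
\end{claim}

\begin{proof}
We may assume that $|v|\le2\delta D$. Consider the test function
$$
\psi(x)=f^\circ\big(xe^{-Dt\la}\big)\,f^\circ\big(xe^{t(D\la+v)}\big)\;.
$$
It is the translate by $-Dt\la$ of a product of the kind considered in
Theorem~\ref{th:equi}, with $a=t(2D\la+v)$. By Theorem~\ref{th:mix},
$m(\psi)=O(e^{-t})$.

In the integral defining $B(\psi)$, write the points of $\Sigma$ as
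$tb+\iota\la$ with $b\in H$ and $|\iota|\le C$. By Theorem~\ref{th:equi} applied
to the vectors \eqref{eq:trans}, the region $|b|\ge\delta D$ contributes $o(1)$.
For $|b|\le\delta D$, Claim~\ref{cl:comp} shows that outside $\mathcal N$
$$
\psi\big(z_0e^{tb+\iota\la}\big)
=\big(\Psi^-(b)-1\big)\big(\Psi^+(b+v)-1\big)+O(\e_t\Omega^-\Omega^+)\;.
$$
Furthermore, $\int\chi(tb+\iota\la)\,d\iota=\tau(s_1)/\tau(\la)$. Condition on the
independent flags $\xi_{-L}$ and $\eta_L$, and use the last assertion of
Claim~\ref{cl:comp}. With a positive Jacobian constant $c_H$, we obtain
$$
B(\psi)=c_H\,t^{r-1}\Big(\int_Hu^-(b)\,u^+(b+v)\,db+o(1)\Big)\;.
$$
The left-hand side is zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:cusp}]
Fix $D$ large enough for all the claims. By Claims~\ref{cl:dead}
and~\ref{cl:supp}, the functions $b\mapsto u^-(-b)$ and $u^+$ are continuous,
non-zero and compactly supported on $H$. Their Fourier transforms are non-zero
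entire functions, so the product of these transforms is not identically zero. The
convolution of the two functions is therefore non-zero, which contradicts
Claim~\ref{cl:conv}.
\end{proof}

\begin{thebibliography}{BHM11}

\bibitem[BPS12]{BPS} B. B\'ar\'any, M. Pollicott, K. Simon, \emph{Stationary
measures for projective transformations: the Blackwell and Furstenberg measures},
J. Stat. Phys. \textbf{148} (2012).

\bibitem[B\'en26]{Ben} T. B\'enard, \emph{Proof of the singularity conjecture for
discrete subgroups of $SL_2(\R)$}, arXiv:2609.17506.

\bibitem[BHZ24]{BHZ} T. B\'enard, W. He, H. Zhang, \emph{Khintchine dichotomy for
self-similar measures}, preprint (2024).

\bibitem[BQ16]{BQ} Y. Benoist, J.-F. Quint, \emph{Random walks on reductive
groups}, Springer, 2016.

\bibitem[BEG20]{BEG} M. Bj\"orklund, M. Einsiedler, A. Gorodnik,
\emph{Quantitative multiple mixing}, J. Eur. Math. Soc. \textbf{22} (2020).

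\bibitem[BG20]{BG} M. Bj\"orklund, A. Gorodnik, \emph{Central limit theorems for
group actions which are exponentially mixing of all orders}, J. Anal. Math.
\textbf{141} (2020).

\bibitem[BHM11]{BHM} S. Blach\`ere, P. Ha\"issinsky, P. Mathieu, \emph{Harmonic
measures versus quasiconformal measures for hyperbolic groups}, Ann. Sci. \'Ec.
Norm. Sup\'er. \textbf{44} (2011).

\bibitem[Bog26]{Bog} N. Bogachev, \emph{Singularity of harmonic measures for
hyperbolic lattices}, arXiv:2609.40357.

\bibitem[Bou12]{Bou} J. Bourgain, \emph{Finitely supported measures on $SL_2(\R)$
which are absolutely continuous at infinity}, Lecture Notes in Math.
\textbf{2050}, Springer, 2012.

\bibitem[CH02]{CH} P. Carmona, Y. Hu, \emph{On the partition function of a
directed polymer in a Gaussian random environment}, Probab. Theory Related Fields
\textbf{124} (2002).

\bibitem[CSY03]{CSY} F. Comets, T. Shiga, N. Yoshida, \emph{Directed polymers in
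a random environment: path localization and strong disorder}, Bernoulli
\textbf{9} (2003).

\bibitem[CV06]{CV} F. Comets, V. Vargas, \emph{Majorizing multiplicative cascades
for directed polymers in random media}, ALEA \textbf{2} (2006).

\bibitem[EM93]{EM} A. Eskin, C. McMullen, \emph{Mixing, counting, and
equidistribution in Lie groups}, Duke Math. J. \textbf{71} (1993).

\bibitem[Fur71]{Fur71} H. Furstenberg, \emph{Random walks and discrete subgroups
of Lie groups}, Advances in Probability and Related Topics, vol.~1, Dekker, 1971.

\bibitem[GT20]{GT} I. Gekhtman, G. Tiozzo, \emph{Entropy and drift for Gibbs
measures on geometrically finite manifolds}, Trans. Amer. Math. Soc. \textbf{373}
(2020).

\bibitem[GLJ93]{GLJ} Y. Guivarc'h, Y. Le Jan, \emph{Asymptotic winding of the
geodesic flow on modular surfaces and continued fractions}, Ann. Sci. \'Ec. Norm.
Sup\'er. \textbf{26} (1993).

\bibitem[JL24]{JL} S. Junk, H. Lacoin, \emph{Strong disorder and very strong
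disorder are equivalent for directed polymers}, arXiv:2402.02562.

\bibitem[KLP11]{KLP} V. A. Kaimanovich, V. Le Prince, \emph{Matrix random
products with singular harmonic measure}, Geom. Dedicata \textbf{150} (2011).

\bibitem[KV83]{KV} V. A. Kaimanovich, A. M. Vershik, \emph{Random walks on
discrete groups: boundary and entropy}, Ann. Probab. \textbf{11} (1983).

\bibitem[KS09]{KS} D. Kelmer, P. Sarnak, \emph{Strong spectral gaps for compact
quotients of products of $PSL(2,\R)$}, J. Eur. Math. Soc. \textbf{11} (2009).

\bibitem[KL23]{KL} O. Khalil, M. Luethi, \emph{Random walks, spectral gaps, and
Khintchine's theorem on fractals}, Invent. Math. \textbf{232} (2023).

\bibitem[KZ25]{KZ} D. M. Kim, A. Zimmer, \emph{A note on the singularity
conjecture for infinite covolume discrete subgroups}, arXiv:2508.05756.

\bibitem[KT26]{KT} P. Kosenko, G. Tiozzo, \emph{Singularity of harmonic measure
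for finitely supported random walks}, arXiv:2609.19115.

\bibitem[Lac10]{Lac} H. Lacoin, \emph{New bounds for the free energy of directed
polymers in dimension $1+1$ and $1+2$}, Comm. Math. Phys. \textbf{294} (2010).

\bibitem[LTV25]{LTV} H. Lee, G. Tiozzo, W. Van Limbeek, \emph{Singularity of
Furstenberg measure for infinite covolume discrete subgroups in higher rank},
arXiv:2508.06329.

\end{thebibliography}

\end{document}
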